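\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\D}{\mathbb D}
\newcommand{\e}{\varepsilon}\newcommand{\id}{\mathrm{id}}
\newcommand{\CT}{\mathcal T}\newcommand{\CS}{\mathcal S}
\newcommand{\CN}{\mathcal N}\newcommand{\CG}{\mathcal G}

\begin{document}
\title[Convex perturbations of the Hopf flow]{Convex perturbations of the Hopf flow: absence of elliptic orbits in dimension $4k$ and the Bernoulli property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The round sphere in $\R^{2n}$ is the basic Morse--Bott contact manifold of prequantization type. For every even $n$ we deform it to a strictly convex $C^\infty$ hypersurface with no elliptic closed characteristic. The deformation is $C^1$-small, and all principal curvatures exceed $1/2-\e$. Thus Ekeland's conjecture fails for smooth hypersurfaces in every dimension divisible by four. The counterexamples in the literature are of class $C^2$. We also show that the round three-sphere is a $C^2$-limit of smooth strictly convex hypersurfaces with Bernoulli Reeb flows.
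\end{abstract}
\maketitle

\section{Introduction}

Call a closed hypersurface $\Sigma\subset\R^{2n}$ \emph{strictly convex} if its second fundamental form is positive definite. If $\Sigma$ encloses the origin, the standard Liouville form restricts to a contact form on it. The closed Reeb orbits are the closed characteristics of $\Sigma$. Such an orbit is \emph{elliptic} if all eigenvalues of its linearized Poincar\'e map have modulus one, and \emph{hyperbolic} if none has.

The Reeb flow of the round sphere is the Hopf flow. In the terminology of Oh and Wang \cite{OW}, the whole sphere is a Morse--Bott locus of prequantization type. Their exponential estimates belong to the analysis by which contact homology is computed from such a locus, and then used to detect closed orbits of other contact forms. When the locus is perturbed by a small Morse function on its orbit space, the extrema of the function become elliptic orbits. The present paper asks how much of this stable behavior survives a general convex perturbation. Its methods are dynamical, and the estimates of \cite{OW} are not used.

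\subsection{Elliptic closed characteristics}

A conjecture going back to Ekeland \cite{E2} says that every strictly convex hypersurface has an elliptic closed characteristic. It was proved under a $\sqrt2$-pinching condition by Ekeland \cite{E1}, under central symmetry by Dell'Antonio, D'Onofrio and Ekeland \cite{DDE}, and for hypersurfaces with finitely many closed characteristics by Long and Zhu \cite{LZ}. Abreu and Macarini \cite{AM} generalized the first two results by means of contact homology. Recently Shibata \cite{Sh} found a counterexample of class $C^2$ in $\R^4$, and his construction was extended to all dimensions in \cite{HP}.

The Reeb field of a $C^2$ hypersurface is only $C^1$. This is below the range of KAM theory, which in the smooth category makes invariant tori, and the non-hyperbolic orbits near them, persistent. We prove that smoothness does not save the conjecture.

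\begin{thm}\label{thm:A}
Let $n\ge2$ be even and let $\e>0$. There is a strictly convex $C^\infty$ hypersurface in $\R^{2n}$ without elliptic closed characteristics. It can be chosen $\e$-close to the unit sphere in the $C^1$ topology, with all principal curvatures greater than $1/2-\e$.
\end{thm}

The number $1/2$ should be compared with Ekeland's pinching theorem, in which the Hessian may vary by any factor less than $2$.

\subsection{Ergodicity}

One reason for the interest in the conjecture is that a generic elliptic orbit prevents ergodicity; see \cite{AM}. Katok \cite{K1} produced ergodic perturbations of the Hopf flow by periodic approximation. Berger and Turaev \cite{BT} produced positive metric entropy near the identity, on a small part of the phase space. One of the tools developed for Theorem \ref{thm:A} gives both properties at once.

\begin{thm}\label{thm:B}
The unit sphere in $\R^4$ is a $C^2$-limit of strictly convex $C^\infty$ hypersurfaces whose Reeb flows are Bernoulli, with non-zero Lyapunov exponents, for the Liouville measure.
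\end{thm}

\begin{rem}
Theorem \ref{thm:A} falls short of a complete answer, because it says nothing about odd $n$. The two theorems concern different hypersurfaces. Those of Theorem \ref{thm:B} are pinched, so they have an elliptic closed characteristic.
\end{rem}

\subsection{The method}

Part \ref{part:models} constructs smooth area-preserving maps with only hyperbolic periodic points. We blow up the singularities of a pseudo-Anosov map, fill the resulting holes with maps of the same kind, and repeat infinitely often. Done directly, this gives finite smoothness. To reach $C^\infty$ we make many holes thin and split the inserted map into factors with frequencies in narrow sectors. Each factor goes into a hole that is long in the matching direction. Part \ref{part:convex} realizes these models by Hamiltonians whose Hessian is bounded below by $-\pi-\e$. Convexity allows any bound above $-2\pi$.

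Several ideas are borrowed.
\begin{itemize}
\item Nested periodic disks and the slicing of isotopies come from Bowen--Franks \cite{BF} and Franks--Young \cite{FY}. The smooth dissipative analogue of our disk map is in \cite{GST}.
\item Slowing down near singularities is due to Katok \cite{K2}. The symplectic blow-up and the use of thin rescalings are from \cite{BT}.
\item The twist models follow Thurston \cite{Th} and Bonatti--Langevin \cite{BL}.
\item Inserting a prescribed transit map into a slow flow is the theme of \cite{BGH}.
\end{itemize}

\subsection{Conventions}

All maps are $C^\infty$ unless stated otherwise. Put $\T=\R/\Z$. On $\C$ we use $I=\pi|w|^2$ and $\theta=\arg w/2\pi\in\T$. In coordinates $(y,J)$ with area form $dJ\wedge dy$, Hamilton's equations are $\dot y=H_J$, $\dot J=-H_y$. Their solutions are the characteristics of $d(J\,dy-H\,dt)$. Hyperbolicity of a closed characteristic does not depend on the choice of a section.

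A diffeomorphism of a compact surface is \emph{totally hyperbolic} if all its periodic points, including those on the boundary, are hyperbolic. The same term applies to a $1$-periodic Hamiltonian through its time-one map. We write $D^2H$ for the Euclidean Hessian in $w$, and we put
\[
\alpha(x)=\frac{\sin2\pi x}{2\pi},\qquad \alpha_\e=\frac{\alpha}{1+\e\alpha}.
\]

We use Moser's theorem \cite{Mo} in its relative and equivariant forms. We also use the following standard consequences of it and of Smale's theorem \cite{Sm}.
\begin{itemize}
\item[(S1)] Two area-preserving embeddings of a finite union of closed disks or rectangles into the interior of a connected surface differ by a compactly supported area-preserving isotopy.
\item[(S2)] A compactly supported area-preserving diffeomorphism of an open disk is generated by a compactly supported Hamiltonian.
\item[(S3)] Let $g$ be an area-preserving diffeomorphism of $\T\times[0,1]$. Suppose that near $J=i$, for $i=0,1$, it is the time-one map of a Hamiltonian $U_i(y,J)$ vanishing on that circle. Let $U$ be obtained by cutting off $U_0$ and $U_1$. Then $g=\phi_\gamma\phi_Ug_0$, where $\phi$ denotes time-one maps, $g_0$ is generated by a compactly supported Hamiltonian, and $\gamma(J)$ equals $0$ near $J=0$ and $c+d(J-1)$ near $J=1$. We call $d\in\Z$ the \emph{twist} and $c$ the \emph{flux}. In particular $g$ is generated by a $1$-periodic Hamiltonian equal to $U_0$ near $J=0$ and to $c+d(J-1)+U_1(y-dt,J)$ near $J=1$.
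\end{itemize}

\part{Totally hyperbolic models}\label{part:models}

This part is organized as follows.
\begin{itemize}
\item Section \ref{sec:blowup} constructs disk maps that are hyperbolic outside a cycle of holes.
\item Sections \ref{sec:compress} and \ref{sec:disk} fill the holes smoothly.
\item Section \ref{sec:models} derives the models needed in Part \ref{part:convex}.
\end{itemize}

\section{Blow-up of pseudo-Anosov maps}\label{sec:blowup}

Let $T_t(X,Y)=(X+tY,Y)$ and $V_a(X,Y)=(X,Y+aX)$. Call an element of $SL_2(\R)/\pm1$ \emph{strict} if it maps the non-zero vectors of the cone $\{|X|\le|Y|\}$ into the interior of this cone. Strict matrices are hyperbolic, and their products are strict. The matrix $V_aT_t$ is strict when $a\ge3$ and $|t|\ge3$.

A \emph{flat surface} has charts with transition maps $z\mapsto\pm z+c$ away from finitely many cone points, whose angles are multiples of $\pi$. Derivatives of maps are computed in these charts.

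\begin{lem}\label{lem:slow}
Let $e^B$ be strict, and regard the quadratic Hamiltonian $h_B$ of $B$ as a function on the cone of angle $k\pi$. The punctured cone has coordinates $(x,\rho)\in\T\times(0,\infty)$, with area form $d\rho\wedge dx$, that have the following property. For every $c>0$ there is a Hamiltonian that equals $h_B$ outside a prescribed neighborhood of the apex, equals $c\rho\,\alpha(kx)/k$ near the apex, and whose time-one map has strict derivative everywhere.

If $k=1$, strictness persists after adding $c\chi(\rho/\rho_0)\rho(\alpha_\e-\alpha)(x)$. Here $\chi$ is a fixed cutoff, and $\rho_0$ and $|\e|$ are small.
\end{lem}

\begin{proof}
Choose linear area-preserving coordinates in which $h_B=\ell XY$ with $\ell>0$. Let $(r,\vartheta)$ be their polar coordinates, and put $x=\vartheta/k\pi$ and $\rho=k\pi r^2/2$. Then $h_B=2\ell\rho\,\alpha(kx)/k$.

Take the Hamiltonian $\kappa(\log r)h_B$. Here $\kappa$ passes monotonically from $c/2\ell$ near the apex to $1$, with $|\kappa'|+|\kappa''|\le\delta$. Its Hessian is $\kappa D^2h_B+O(\delta)$, and $\log r$ changes by a bounded amount in unit time. So the derivative of the time-one map is $O(\delta)$-close to $e^{\kappa B}$ for some $\kappa$ between $1$ and $c/2\ell$. These matrices form a compact set of strict matrices, so a small $\delta$ works. The additional term has Hessian $O(\e)$ in flat charts, uniformly in $\rho_0$.
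\end{proof}

Suppose that near a cone point a map is the time-one map of $h_B$ followed by an isometry. We replace $h_B$ by the Hamiltonian of the lemma and add the circle $\rho=0$. We call this the \emph{blow-up with rate $c$}. The new map is smooth up to the added circle. Its periodic points there are the zeros of $\alpha(kx)$, and they are hyperbolic. To \emph{fill} the circle means to glue in a disk, of any area, carrying a map with the same germ.

Let $\D_a$ be the closed disk of radius $a$ about $0$, and let $\D=\D_1$. Fix a Hamiltonian on $\D$ equal to $(I-\pi)\alpha(\theta)$ near $\partial\D$. Let $b^t$ be its flow, and put $b=b^1$.

\begin{prop}\label{prop:holes}
Let $m\ge3$ be a power of $3$. Let $\iota_1,\dots,\iota_m:\D\to\operatorname{int}\D$ be affine maps with disjoint images and the same positive determinant. There is an area-preserving diffeomorphism $F$ of $\D$, equal to $b$ near $\partial\D$, such that
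\[
F\iota_j=\iota_{j+1}\quad(j<m),\qquad F\iota_m=\iota_1b,
\]
and all periodic points outside the open holes $\iota_j(\operatorname{int}\D)$ are hyperbolic.
\end{prop}

\begin{proof}
The matrix $V_3T_3$ acts on the flat sphere $P=(\R^2/\Z^2)/\pm1$. It fixes the cone point $0$ and permutes the other three cyclically. Blow up $0$ with rate $1$ and the others with rate $1/3$. Fill the latter with disks of equal area, each mapped to the next by $b^{1/3}$. By Moser's theorem the result is an area-preserving map of $\D$, equal to $b$ near the boundary. It has three holes, with return map $b$, and their common relative area is any prescribed number in $(0,1/3)$. Periodic points off the holes and off the boundary have strict derivative.

Given such a map $F$ with $m$ holes and a map $F'$ with three, redefine $F$ on $\iota_m(\D)$ to be $\iota_1F'\iota_m^{-1}$. This gives $3m$ holes, of any relative area less than $1/3m$. Finally, conjugate by a diffeomorphism from (S1) to obtain the prescribed embeddings.
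\end{proof}

\section{The compression lemma}\label{sec:compress}

Let $\Lambda\ge200$ be a power of $3$, and put $M=\Lambda^2$, $m=9M$ and $\epsilon=1/(100\Lambda)$. Let $R_j$ be the rotation by $-\pi j/M$. Define
\[
\iota_j(z)=z_j+\epsilon A_jz,\qquad
A_j=\begin{cases}\operatorname{diag}(\Lambda,\Lambda^{-1})R_j,&1\le j\le M,\\ \id,&M<j\le m.\end{cases}
\]
The first $M$ holes are horizontal ellipses with semi-axes $1/100$ and $1/(100M)$. The others are disks of radius $\epsilon$. So the centers $z_j$ can be chosen to make all holes disjoint and contained in $\operatorname{int}\D_{1/2}$.

Let $\CG_a$ be the group of area-preserving diffeomorphisms of $\R^2$ supported in $\D_a$. Put $\|u\|_s=\|D^su\|_{L^4}$ and $|\psi|_s=\|\psi-\id\|_s$. For $u$ supported in $\D$ we have $\|Du\|_\infty\le C\|u\|_2$. The chain rule and the Gagliardo--Nirenberg inequalities give
\begin{equation}\label{eq:comp}
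\|v\circ\phi^{-1}\|_s\le C_s\big(\|v\|_s+\|Dv\|_\infty|\phi|_s\big),\qquad s\ge2.
\end{equation}
This holds for compactly supported $v$ and compactly supported area-preserving $\phi$ with $\|D\phi\|_\infty\le2$. The constant does not depend on the supports.

\begin{lem}\label{lem:compress}
For every integer $r\ge2$ there are $\Lambda$ and $\delta>0$ with the following property. Every $\Psi\in\CG_{1/2}$ with $|\Psi|_2\le\delta$ factors as $\psi_{2M}\cdots\psi_1$, with $\psi_j\in\CG_{3/4}$, in such a way that $\CT\Psi=\prod_{j\le2M}\iota_j\psi_j\iota_j^{-1}$ satisfies
\[
|\CT\Psi|_2\le\tfrac12|\Psi|_2,\qquad |\CT\Psi|_s\le\tfrac12|\Psi|_s+1\quad(2\le s\le r).
\]
For every $s$, the number $|\CT\Psi|_s$ is bounded in terms of $r$, $s$ and $|\Psi|_s$.
\end{lem}

\begin{proof}
\emph{Step 1: a chart without loss of derivatives} (compare \cite{EM}). Let $\mathcal B$ be the Bogovskii operator of a bump function supported in $\D_{1/4}$. It is a right inverse of the divergence on compactly supported functions of mean zero. It preserves supports in $\D_a$ for $a\ge1/4$, and it is a pseudodifferential operator of order $-1$ \cite{CM}. Put $\CN(u)=\mathcal B(\det Du)$. For $u$ supported in $\D$,
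\begin{equation}\label{eq:N}
\|\CN(u)\|_s\le C_s\|u\|_2\|u\|_s,\qquad s\ge2.
\end{equation}
The map $\id+u$ has Jacobian one exactly when $u+\CN(u)$ is divergence-free.

Conversely, let $v$ be smooth, divergence-free and supported in $\D_{3/4}$, with $\|v\|_2$ small. The iteration $u\mapsto v-\CN(u)$ is a contraction near $0$ in $\|\cdot\|_2$. We check that its limit is smooth under a smallness condition independent of $s$. For $s\le3$ the iterates are bounded by \eqref{eq:N}. For $s\ge4$, put $[u]_s=\max_{|a|=s-1}\|D\partial^au\|_{L^4}$. Commuting $\partial^a$ with $\mathcal B$ and applying Leibniz' rule gives
\[
[\CN(u)]_s\le C\|u\|_2[u]_s+C_s\|u\|_{s-1}^2,
\]
with $C$ independent of $s$. By induction on $s$, the iterates are bounded in $\|\cdot\|_s$ in terms of $s$ and $\|v\|_s$. So the small solution of $u+\CN(u)=v$ is smooth, and $\id+u\in\CG_{3/4}$.

\emph{Step 2: the linear splitting.} Write $\Psi=\id+u$ and $u+\CN(u)=i\nabla S$, with $S$ supported in $\D_{1/2}$. Then $\|S\|_{s+1}\le C_s|\Psi|_s$. From now on $2\le s\le r$, and $C$ depends only on $r$.

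Take a smooth partition of unity $p_1,\dots,p_M$ on the circle of unoriented directions. We require $p_j$ to be supported within angle $\pi/M$ of $R_j^{-1}e_1$, with $l$-th derivative $O(M^l)$. Regard the $p_j$ as Fourier multipliers. Let $S^{\rm lo}$ be the mollification of $S$ at a scale $\tau<1/8$. Let $\chi$ be supported in $\D_{3/4}$ and equal to $1$ on $\D_{5/8}$. Define
\[
S_j=\chi\,p_j(D)(S-S^{\rm lo})\quad(j\le M),\qquad S_j=S^{\rm lo}/M\quad(M<j\le2M).
\]
Then $\sum S_j=S$.

For $j\le M$ and $|a|=s+1$, the symbols $p_j(A_j^T\zeta)\zeta^a/\zeta_1^{s+1}$ are smooth functions of $\zeta_2/\zeta_1$. Their supports and derivatives are bounded independently of $j$ and $\Lambda$. Also $|A_j^{-1}e_1|=\Lambda^{-1}$. Mikhlin's theorem therefore gives
\[
\|(p_j(D)f)\circ A_j^{-1}\|_{s+1}\le C\|\partial_1^{s+1}(f\circ A_j^{-1})\|_{L^4}\le C\Lambda^{-s-1}\|f\|_{s+1}.
\]
The terms in which $\chi$ is differentiated are bounded by a constant depending on $\Lambda$ times $\|S-S^{\rm lo}\|_{W^{s,4}}\le C\tau\|S\|_{s+1}$. Choosing $\tau$ small in terms of $\Lambda$, we get
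\begin{equation}\label{eq:sector}
\|S_j\circ A_j^{-1}\|_{s+1}\le C\Lambda^{-s-1}|\Psi|_s,\qquad j\le M.
\end{equation}

\emph{Step 3: the factors.} Let $C'$ denote constants that may also depend on $\Lambda$ and $\tau$. Let $u_j$ be the small solution of $u_j+\CN(u_j)=i\nabla(S_1+\dots+S_j)$, and put $\Phi_j=\id+u_j$. Then $\Phi_0=\id$ and $\Phi_{2M}=\Psi$. Define $\psi_j=\Phi_j\Phi_{j-1}^{-1}$.

For small $\delta$, \eqref{eq:N} gives $\|u_j\|_s\le C'|\Psi|_s$ and $\|\CN(u_j)\|_s\le C'\delta|\Psi|_s$. We have
\[
A_j\psi_jA_j^{-1}-\id=v_j\circ(A_j\Phi_{j-1}A_j^{-1})^{-1},\qquad v_j=A_j(u_j-u_{j-1})\circ A_j^{-1}.
\]
The field $v_j$ differs from $i\nabla(S_j\circ A_j^{-1})$ by at most $C'\delta|\Psi|_s$ in $\|\cdot\|_s$, and $\|Dv_j\|_\infty\le C'\delta$. By \eqref{eq:comp},
\[
|A_j\psi_jA_j^{-1}|_s\le C\|S_j\circ A_j^{-1}\|_{s+1}+C'\delta|\Psi|_s.
\]
Rescaling by $\epsilon$ multiplies $|\cdot|_s$ by $\epsilon^{3/2-s}$. The holes are disjoint, and $M^{1/4}\epsilon^{3/2-s}\le C\Lambda^{s-1}$. With \eqref{eq:sector} this gives
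\[
|\CT\Psi|_s\le(C\Lambda^{-2}+C'\delta)|\Psi|_s+C\Lambda^{s-3}\|S^{\rm lo}\|_{s+1}.
\]
The last term is at most $C\Lambda^{-1}|\Psi|_2$ if $s=2$, and at most $C'\delta$ in general. Choose $\Lambda$, then $\tau$, then $\delta$. The final assertion of the lemma follows from Step 1 and \eqref{eq:comp}.
\end{proof}

\section{A totally hyperbolic disk}\label{sec:disk}

\begin{thm}\label{thm:disk}
There is a totally hyperbolic area-preserving $C^\infty$ diffeomorphism of $\D$ that equals $b$ near $\partial\D$.
\end{thm}

\begin{proof}
For each $r\ge2$ fix the data $\Lambda_r,\delta_r,\CT_r$ of Lemma \ref{lem:compress}, with $\delta_r$ decreasing in $r$. Let $F_r$ be the map of Proposition \ref{prop:holes} for these holes. By (S2), $b^{-1}F_r$ is generated by a Hamiltonian $K_r$ compactly supported in $\operatorname{int}\D$.

Each level $l=0,1,\dots$ will have a type $r(l)\ge2$, where $r(l)$ is nondecreasing and tends to infinity. A subscript $(l)$ refers to the data of type $r(l)$. The map $b^{-1}F_r$ is too large for Lemma \ref{lem:compress}, so we first make it small by slicing.

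\emph{Slicing.} Let $g\in\{3,4\}$, and let $K(t,z)$, $0\le t\le1$, be compactly supported in $\operatorname{int}\D$. Define
\[
(\CS^gK)\big(t,\iota_{(g-1)M+j}(z)\big)=\frac{\epsilon^2}{M}K\Big(\frac{t+j-1}{M},z\Big),\qquad1\le j\le M,
\]
and extend by zero. Its time-one maps in these $M$ holes, read in $\D$ and composed in order, give the time-one map of $K$. Moreover $\sup|D^3\CS^gK|\le\frac12\sup|D^3K|$, since $1/(M\epsilon)=100/\Lambda$.

For $l<\kappa$, let $C_{l,\kappa}$ be the time-one map of
\[
\CS^3_{(l)}\cdots\CS^3_{(\kappa-2)}\CS^4_{(\kappa-1)}K_{(\kappa)}.
\]
For fixed $l$ these maps have disjoint supports, which lie in the holes numbered $2M+1,\dots,4M$.

Choose $d(r)\ge1$ so large that $|C_{\kappa-d(r),\kappa}|_2\le2^{-r}\delta_r$ whenever $r(\kappa)=r$, whatever the earlier types are. Put $\kappa^*=\kappa-d(r(\kappa))$. For a given type $r$, only finitely many maps can occur as $C_{\kappa^*,\kappa}$. So we may let $r(\kappa)$ grow so slowly that, for large $\kappa$,
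\begin{equation}\label{eq:growth}
2^{d(r(\kappa))}\Big(1+\max_{2\le s\le r(\kappa)}|C_{\kappa^*,\kappa}|_s\Big)\le\kappa.
\end{equation}
Then $\kappa^*\to\infty$, and the products
\[
B_l=\prod_{\kappa^*<l<\kappa}C_{l,\kappa},\qquad E_l=\prod_{\kappa^*=l}C_{l,\kappa}
\]
are finite. The second has at most one factor of each type $r\ge r(l)$, so $|E_l|_2\le\delta_{(l)}/2$. By \eqref{eq:growth}, $\sum_l2^{-l}|E_l|_s<\infty$ for every $s$.

\emph{The recursion.} Fix a large $L$. Put $\Psi_L=\id$, and define
\[
\Psi_l=E_l\circ\CT_{(l)}\Psi_{l+1}\quad(l<L),\qquad f_l=F_{(l)}B_l\Psi_l.
\]
The two factors of $\Psi_l$ have disjoint supports. By induction $\Psi_l\in\CG_{1/2}$ and $|\Psi_l|_2\le\delta_{(l)}$, so the recursion is defined.

The map $f_l$ equals $F_{(l)}$ near the complement of the open holes, and it permutes the holes cyclically. In one cycle, the first $2M$ holes contribute $\Psi_{l+1}$, the next $M$ contribute $B_{l+1}$, the next $M$ contribute $b^{-1}F_{(l+1)}$, and the last step contributes $b$. Hence, with $m$ and $\iota_1$ taken at level $l$,
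\begin{equation}\label{eq:renorm}
f_l^{\,m}\iota_1=\iota_1f_{l+1}.
\end{equation}

If $r(l)\ge s$, then $|\Psi_l|_s\le|E_l|_s+1+\frac12|\Psi_{l+1}|_s$. So $|\Psi_l|_s$ is bounded independently of $L$. The last assertion of Lemma \ref{lem:compress} gives such a bound for the finitely many remaining $l$. A diagonal subsequence therefore converges in $C^\infty$ at every level as $L\to\infty$. The limits, again called $f_l$, have the properties stated in the previous paragraph.

Now consider a periodic point of some $f_l$. If it lies outside the open holes, it is hyperbolic. Otherwise, by \eqref{eq:renorm}, its orbit corresponds to a periodic orbit of $f_{l+1}$ with the same multipliers and a smaller period. Induction on the period shows that every $f_l$ is totally hyperbolic.
\end{proof}

From now on, a cone point of angle $\pi$ that is blown up with rate $1$ is always filled with this map.

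\section{Three models}\label{sec:models}

View the flat sphere $P$ as $\T\times[0,\frac12]$, with $X\sim-X$ on both boundary circles. Let $u(Y)$ have integer end values and derivative $\pm4$ near each end. Consider the map $(X,Y)\mapsto V_4(X+u(Y),Y)$, which fixes the four cone points. Blow up $(0,0)$ and $(0,\frac12)$ with prescribed rates. Blow up the other two with rate $1$, and fill them with small disks.

We obtain an area-preserving diffeomorphism $g_u$ of an annulus. By Moser's theorem this annulus has area coordinates $(y,J)$ that, up to scale, extend $(x,\rho)$ at the lower end and $(-x,\mathrm{const}-\rho)$ at the upper end. If $|u'|\ge4$ everywhere, then $g_u$ is totally hyperbolic.

For an integer $k\ge1$ write
\[
\beta(x)=\frac{\alpha(kx)}k,\qquad \beta_\nu=\frac{\beta}{1+\nu\beta}.
\]
We will use the identities $\beta_\nu/(1+\nu'\beta_\nu)=\beta_{\nu+\nu'}$ and $-\beta_\nu(-x)=\beta_{-\nu}(x)$. In the models, time is denoted by $\sigma$.

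\begin{lem}[Strip]\label{lem:strip}
For a suitable $k$ there is a smooth family of totally hyperbolic Hamiltonians $G(\sigma,y,J)$ on $\T\times[0,1]$, indexed by $\nu_0,\nu_1\in[-2,2]$, such that $-\frac12\le G_J\le\frac32$ and
\[
G=J\beta_{\nu_0}(y)\ \text{ near }J=0,\qquad
G=c+(J-1)\big(1+\beta_{\nu_1}(y-\sigma)\big)\ \text{ near }J=1.
\]
There is also a totally hyperbolic $G^0$ equal to $J\beta(y)$ near $J=0$ and to $(J-1)\beta(y)$ near $J=1$.
\end{lem}

\begin{proof}
Take $g_u$ with $u'\ge4$ and both rates equal to $1$. Adding an increasing unit step to $u$ changes the twist $d$ by $\pm1$, so we may assume $d\ne0$. After the reflection $y\mapsto-y$ we may assume $d>0$. Let $G^1$ be the Hamiltonian given by (S3).

For $0\le j<l$ and $J\in[j,j+1]$, put
\[
\tilde G(\sigma,y,J)=G^1(\sigma,y-jd\sigma,J-j)+jd(J-j)+c_j.
\]
For suitable constants $c_j$ this is smooth and totally hyperbolic. Let $k=ld$ be large. By Lemma \ref{lem:slow} we may replace $\alpha$ by $\alpha_{\nu_0/k}$ at the lower end and by $\alpha_{\nu_1/k}$ at the upper end. Then $G=\tilde G(\sigma,ky,lJ)/(kl)$ has the stated germs, and $-C/k\le G_J\le1+C/k$.

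For $G^0$, take $\nu_0=\nu_1=0$. Extend $G$ to $[1,2]$ by $2c-G(\sigma,y,2-J)$, and call the result $\hat G$. Extend $\hat G$ to $[2,4]$ by $2c-\hat G(\sigma,-y,J-2)$. Then rescale $J$.
\end{proof}

The integer $k$ is now fixed.

\begin{lem}[Core]\label{lem:core}
There is a totally hyperbolic Hamiltonian on $\D$ equal to $(I-\pi)\beta(\theta)$ near $\partial\D$.
\end{lem}

\begin{proof}
Take the cylinder $(\R/2k\Z)\times[0,1]$. Fold each interval $[2j,2j+2]$ of the lower circle at its midpoint, and fold the upper circle by $X\sim-X$. This gives a flat sphere tiled by unit squares. It has one cone point of angle $k\pi$ and $k+2$ others of angle $\pi$.

Let $a\ge3$ be divisible by the circumferences of all horizontal and vertical cylinders of squares. Twisting in these cylinders gives affine maps with derivatives $T_a$ and $V_a$, and they fix all vertices. Near each cone point, the $k$-th power of their composition is the time-one map of $h_B$, where $e^B=(V_aT_a)^k$. Blow up all cone points with rate $1$ and fill all but the first. Moser's theorem and (S2) give the Hamiltonian.
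\end{proof}

The last model tolerates the infinite shear produced by a saddle.

\begin{lem}[Layer]\label{lem:layer}
Given $c_\pm>0$, there are $L>0$ and a Hamiltonian $K^0(\sigma,y,J)$ on $\T\times[-1,1]$, equal to $c_\pm(J\mp1)\beta(y)$ near $J=\pm1$, whose time-one map $g$ has the following property. Let $\tau_1,\dots,\tau_l$ be functions on $[-1,1]\setminus\{0\}$ such that:
\begin{itemize}
\item each $\tau_j$ is an integer constant on each component of $\{|J|\ge3/4\}$;
\item $J\tau_j'\le0$ everywhere, and $|\tau_j'|\ge L$ for $0<|J|\le1/2$.
\end{itemize}
Put $S_j(y,J)=(y+\tau_j(J),J)$. Then every fixed point of $gS_l\cdots gS_1$ at which this map is defined is hyperbolic.
\end{lem}

\begin{proof}
Use $g_u$ with rates $c_\pm$. Choose the coordinates so that $\{|J|\le3/4\}$ is a flat horizontal band away from the blow-ups, on which $y=X$ and $J$ is affine in $Y$. Where $|J|\ge1/2$, take $|u'|\ge4$, with the sign of the shear that the $\tau_j$ produce on that side. On $|J|\le1/2$, add a step and a bump to $u$ so that twist and flux vanish. Let $\bar K$ be the Hamiltonian from (S3), and put $K^0=\bar K(\sigma,ky,J)/k$.

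Then $gS_j$ covers the map $g_{u+k\tau_j}$. For large $L$ we have $|\frac{d}{dY}(u+k\tau_j)|\ge4$ wherever it is defined, so this map has strict derivative on the flat part. On the filled disks and near the boundary it equals $g_u$.
\end{proof}

\part{Convex realization}\label{part:convex}

This part is organized as follows.
\begin{itemize}
\item Sections \ref{sec:farey} and \ref{sec:cross} change the rotation number of a totally hyperbolic Hamiltonian while controlling its Hessian.
\item Section \ref{sec:induction} improves the Hessian bound of the core.
\item Sections \ref{sec:proofA} and \ref{sec:proofB} prove Theorems \ref{thm:A} and \ref{thm:B}.
\end{itemize}

\section{Farey annuli}\label{sec:farey}

Fractions are reduced and have positive denominators. Two fractions $p/q$ and $p'/q'$ are \emph{neighbors} if $|p'q-pq'|=1$.

\begin{defn}
Let $|\nu|\le1$. A $1$-periodic Hamiltonian has \emph{type $(p/q,\nu)$} along the circle $I=I_0$ if near this circle
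\[
H=c+(I-I_0)\Big(\frac pq+\frac1{q^2}\beta_\nu(q\theta-pt+\varphi)\Big)
\]
for some constants $c,\varphi$. We call $p/q$ its rotation number there. A \emph{block} is a totally hyperbolic Hamiltonian on a round disk or annulus centered at $0$ that has a type along each boundary circle.
\end{defn}

Rotations, additive constants and the rescalings $a^2H(t,w/a)$ preserve types and bounds on $D^2H$. So two blocks can be glued whenever the outer type of one equals the inner type of the other.

\begin{lem}\label{lem:farey}
There is a constant $C$ with the following property. Let $p/q,p'/q'\in[-1,1]$ be neighbors with $\frac12\le q'/q\le2$, and let $|\nu|,|\nu'|\le1$. There is a block on an annulus $1\le I\le I_1$, where $1/(4q)\le I_1-1\le C/q$, with inner type $(p/q,\nu)$, outer type $(p'/q',\nu')$, and
\[
\|H-(p/q)I\|_{C^2}\le C/q
\]
in the variables $(t,\theta,I)$. In particular $D^2H\ge2\pi p/q-C/q$, after enlarging $C$.
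\end{lem}

\begin{proof}
Put $\eta=p'q-pq'$ and $\varrho=q'/q-1\in[-\frac12,1]$. Let $G$ be a strip from Lemma \ref{lem:strip}. Define
\begin{gather*}
t=q\sigma+(q'-q)y,\qquad \theta=p\sigma+(p'-p)y,\\
I=1+\frac{J+\varrho G}{q},\qquad H=\frac pqI+\frac{\eta G}{q^3}.
\end{gather*}
The first line is an automorphism of $\T^2$, and $1+\varrho G_J\ge1/4$. So $(t,\theta,I)$ are coordinates, and $H$ is a function of them. We have $q\theta-pt=\eta y$ and $q'\theta-p't=\eta(y-\sigma)$. The form $I\,d\theta-H\,dt$ differs from $\eta q^{-2}(J\,dy-G\,d\sigma)$ by a closed form, so $H$ is totally hyperbolic.

As a function of $(\sigma,y,q(I-1))$, $G$ has derivatives bounded uniformly in $\varrho,\nu_0,\nu_1$. These three variables are affine in $(t,\theta,I)$ with coefficients $O(q)$. This proves the estimate.

Substituting the germs of $G$ gives the inner type $(p/q,\eta(\nu_0+\varrho))$ and the outer type $(p'/q',\eta(\nu_1+\frac{\varrho}{1+\varrho}))$. For the second, use
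\[
\frac{1+x}{1+\varrho+\varrho x}=\frac1{1+\varrho}+\frac{x}{(1+\varrho)(1+\varrho+\varrho x)}.
\]
Suitable $\nu_0,\nu_1\in[-2,2]$ give the prescribed $\nu,\nu'$.
\end{proof}

\begin{defn}
Let $\eta=\pm1$ and $\mu>0$. Property $\mathrm P_\eta(\mu)$ says that, for all large $N$ and all $|\nu|\le1$, there is a disk block of type $(\eta/N,\nu)$ with $D^2H\ge-\mu$.
\end{defn}

\begin{lem}\label{lem:base}
$\mathrm P_{\pm1}(\mu)$ holds for large $\mu$.
\end{lem}

\begin{proof}
If $H$ is the core of Lemma \ref{lem:core}, then $\eta I+H(t,e^{-2\pi i\eta t}w)$ is a block of type $(\eta/1,0)$. Attach annuli from $\eta/j$ to $\eta/(j+1)$ for $1\le j<N$. Their Hessians are bounded independently of $j$.
\end{proof}

\section{Crossing a resonance}\label{sec:cross}

The estimate of Lemma \ref{lem:farey} is not good enough at fractions with small denominator. We cross these by opening a chain of islands.

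\begin{lem}\label{lem:cross}
Assume $\mathrm P_\eta(\mu')$. Let $p/q$ be a fraction with $q\ge2$, and let $\e>0$. There is an annular block with
\[
D^2H\ge2\pi p/q-\max(\e,\mu'/q)
\]
whose inner and outer rotation numbers are neighbors $p/q-\eta/(qq')$ and $p/q+\eta/(qq'')$ of $p/q$. Their denominators $q',q''$ can be taken arbitrarily large. If $q=2$, there is also a disk block with the same estimate and such an outer rotation number.
\end{lem}

\begin{proof}
Let $R$ be the rotation by $2\pi p/q$, and put $\Theta(t,w)=(t+1,R^{-1}w)$. We construct a $\Theta$-invariant Hamiltonian $\hat H$ and set
\begin{equation}\label{eq:frame}
H(t,w)=\frac pqI+\hat H(t,e^{-2\pi ipt/q}w).
\end{equation}
This is $1$-periodic. Its closed trajectories correspond to those of $\hat H$, and the eigenvalues of $D^2H$ exceed those of $D^2\hat H$ by $2\pi p/q$.

\emph{Step 1: an autonomous flow.} Let $\Omega$ be a round annulus, or a round disk in the second case, with $q$ small round disks removed that are permuted by $R$. Choose an $R$-invariant Morse function $h:\Omega\to[-2,2]$ with $\eta h=-2$ on the small circles and $\eta h=2$ on the rest of the boundary. We require its critical points to form one $R$-orbit of saddles at level $0$. Thus $\{h=0\}$ is a pendulum separatrix with $q$ islands, or a figure eight in the second case.

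The edges $e$ of this graph are permuted freely by $R$. Choose $c_e\in\Z/q$ with $c_{R^{-1}e}=c_e+1$. Choose equivariantly disjoint arcs $\Sigma_e$, transverse to the levels of $h$, which cross $e$ and run from $h=-2$ to $h=2$. For $\pm h>0$, the flow of $h$ carries $\Sigma_e$ to the next arc $\Sigma_{e^\pm}$ in a time $\tau_e(h)$. As $h\to0$, we have $\tau_e\to\infty$, and $h\tau_e'$ tends to a negative limit.

Multiply the area form by a positive $R$-invariant function equal to $1$ near $\{h=0\}$. In this way we can prescribe $\tau_e$ away from $0$. We arrange that:
\begin{itemize}
\item $h\tau_e'\le0$, with strict inequality for $0<|h|\le1/2$;
\item for $\pm h\ge3/4$, $\tau_e$ is a constant positive integer congruent to $c_{e^\pm}-c_e$ modulo $q$.
\end{itemize}

Let $\sigma_e$ be the flow time measured from $\Sigma_e$, so that the area form is $dh\wedge d\sigma_e$. For a large integer $N\equiv1\pmod q$, put
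\[
y_e=(t-N\sigma_e-c_e)/q\in\T.
\]
This family of functions is $\Theta$-invariant. Call the components of $\{|h|\ge1\}$ \emph{collars}. On a collar the flow of $h$ has a constant period $\tau$ and a time coordinate $\sigma\in\R/\tau\Z$. By our congruences, the $y_e$ fit together there into one smooth function $y$. Put $\bar\tau=\tau/q$ if the collar is $R$-invariant, and $\bar\tau=\tau$ otherwise.

\emph{Step 2: the inserted Hamiltonian.} Take $K^0$ from Lemma \ref{lem:layer}. The rate is $1$ on the side $\eta h>0$. On the other side it is $1/2$ for the pendulum and $1$ for the figure eight. For small $\sigma_0$, let $a(\sigma)$ be supported in $(0,\sigma_0)$, with integral $1$ and $0\le a\le2/\sigma_0$. On the boxes $\{0\le\sigma_e\le\sigma_0,\ |h|\le1\}$ put
\[
K(\sigma_e,y_e,h)=a(\sigma_e)\,K^0\Big(\int_0^{\sigma_e}a,\ y_e,\ h\Big).
\]
Put $K=0$ on the rest of $\{|h|\le1\}$.

Near a circle $h=1$ we then have $K=\bar\tau^{-1}\bar a(\sigma/\bar\tau)(h-1)\beta(y)$. By the choice of rates, $\bar a$ is $1$-periodic with mean $1$. Let $\Gamma$ be the Hamiltonian on $\T\times[0,N]$ made of $N$ stacked copies of $G^0$. Compose the isotopy of the first copy with the loop generated by $(\bar a-1)\chi(J)J\beta(y)$, where $\chi$ is a cutoff at $J=0$. This keeps the time-one map and changes the germ at $J=0$ to $\bar aJ\beta(y)$. On the collar put
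\[
K=(N\bar\tau)^{-1}\,\Gamma\big(\sigma/\bar\tau,\ y,\ N(h-1)\big).
\]
On a collar with $h\le-1$ use $-(N\bar\tau)^{-1}\Gamma(\sigma/\bar\tau,y,-N(h+1))$. All of this can be done $\Theta$-equivariantly.

The derivative $K_h$ is bounded independently of $N$. So for large $N$ we may define $\tilde h$ and $\hat H$ by
\begin{equation}\label{eq:implicit}
h=\tilde h+\frac qNK(\sigma,y,\tilde h),\qquad \hat H=\frac{\tilde h}N.
\end{equation}
Here $\tilde h=h$ on $\{|h|=1\}$, on $\{|h|=2\}$, and on $\{|h|\le1\}$ outside the boxes.

\emph{Step 3: hyperbolicity.} From \eqref{eq:implicit},
\begin{equation}\label{eq:forms}
h\,d\sigma-\hat H\,dt=-\frac qN\big(\tilde h\,dy-K\,d\sigma\big).
\end{equation}
So the trajectories of $\hat H$ are those of $K$, with $\sigma$ as time. In the collars, closed trajectories are hyperbolic because $G^0$ is totally hyperbolic. The saddles of $h$ are hyperbolic too.

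Every other closed trajectory crosses the sections $\Sigma_e\times\R$. The map from one section to the next is $g$ followed by the shear
\[
y\mapsto y+(N\tau_e(h)+c_e-c_{e^\pm})/q.
\]
For large $N$, Lemma \ref{lem:layer} shows that this trajectory is hyperbolic.

\emph{Step 4: the Hessian.} So far the position of $\Omega$ in the plane has played no role. By the equivariant Moser theorem, identify $\Omega$, with its new area form, with a rescaled copy of the round domain. We do this so that near each boundary circle
\begin{equation}\label{eq:polar}
\sigma=\pm\tau\theta,\qquad h-h_0=\pm(I-I_0)/\tau,
\end{equation}
in polar coordinates about the center of that circle. The sign is $-\eta$ on the inner circle of the annulus and $\eta$ on all the others.

For each $R$-orbit of boxes, fix a segment of length $\ell$ in the interior, with all the $R$-images of these segments disjoint. For small $\sigma_0$, apply (S1) in the quotient by $R$, with its cone point removed if there is one. This makes each box, affinely in $(\sigma,h)$, a thin rectangle along one of the segments, with length $\ell$ in the $\sigma$ direction. Then $|d\sigma|=\sigma_0/\ell$ on the boxes.

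Fix this identification and let $N\to\infty$. The Hessian of $h/N$ is $O(1/N)$. On a collar, $\hat H-h/N$ is $N^{-3}$ times a function of $(\sigma,y,Nh)$ with bounded derivatives, so its Hessian is $O(1/N)$. On a box, $\hat H-h/N=-qN^{-2}K(\sigma,y,\tilde h)$ has Hessian
\[
-q^{-1}K_{yy}\,d\sigma\otimes d\sigma+O(1/N).
\]
The first term is at most $C\sigma_0/\ell^2$. Choosing $\sigma_0$ small and then $N$ large gives $|D^2\hat H|\le\e$ on $\Omega$.

\emph{Step 5: the boundary.} Near a boundary circle, \eqref{eq:implicit} gives
\[
\hat H=\mathrm{const}+\frac{h-h_0}{N}\big(1-\nu\beta_\nu(y)\big),\qquad \nu=\frac q{N\bar\tau}.
\]
We use the sign from \eqref{eq:polar}.

On an $R$-invariant circle put $q'=N\bar\tau$ and $p'=(pq'\pm1)/q$. In the fixed frame of \eqref{eq:frame} we have $y=\mp(q'\theta-p't)+\mathrm{const}$. Since $y$ is $\Theta$-invariant, $p'$ is an integer. So $p'/q'=p/q\pm1/(qq')$ is a neighbor of $p/q$, and $H$ has type $(p'/q',\mp\nu)$.

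On a small circle, the congruences of Step 1 give $q\mid\tau$. Put $N'=N\tau/q$. In the time variable $t/q$, the Hamiltonian $q\hat H$ has type $(\eta/N',-\eta\nu)$ about the center of this circle. Take a disk block $H'$ of this type from $\mathrm P_\eta(\mu')$, adjusted in size, phase and additive constant. Fill one small disk with $q^{-1}H'(t/q,\cdot)$, and the others by $\Theta$-invariance. On these disks $D^2\hat H\ge-\mu'/q$.
\end{proof}

\section{Improving the Hessian bound}\label{sec:induction}

\begin{prop}\label{prop:P}
$\mathrm P_{1}(\mu)$ holds for every $\mu>0$, and $\mathrm P_{-1}(\mu)$ holds for every $\mu>\pi$.
\end{prop}

\begin{proof}
Let $\mu_\pm$ be the infimum of the numbers $\mu$ for which $\mathrm P_{\pm1}(\mu)$ holds. Both are finite by Lemma \ref{lem:base}.

Fix $\e>0$ and an integer $Q\ge3$ with $C/Q<\e$, where $C$ is the constant of Lemma \ref{lem:farey}. List in order the fractions in $[0,\frac12]$ with denominator at most $2Q$. Call one \emph{low} if its denominator is less than $Q$. Consecutive terms are neighbors, and the sum of their denominators exceeds $2Q$. So no two low terms are consecutive. Two consecutive terms that are not low satisfy the hypotheses of Lemma \ref{lem:farey}.

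Let $p/q$ be low, and let $p'/q'$ be an adjacent term. The neighbors of $p/q$ on that side with denominator at least $q'$ are $(p'+jp)/(q'+jq)$, $j\ge0$. Consecutive ones again satisfy the hypotheses of Lemma \ref{lem:farey}. Thus all neighbors of large denominator that lie between two successive low terms can be joined by annuli with denominators at least $Q$.

Let $\mu'>\mu_-$. Start with the disk block of Lemma \ref{lem:cross} at $1/2$, with $\eta=-1$. Move outward through decreasing rotation numbers. Use Lemma \ref{lem:cross} with $\eta=-1$ at each low fraction in $(0,\frac12)$, and the annuli above in between. We can end at $(1/N,\nu)$ for any $N>2Q$ and $|\nu|\le1$. At the low fractions $p\ge1$ and $q\ge2$, so the resulting disk block satisfies
\[
D^2H\ge-\max\big(\e,(\mu'-2\pi)/2\big).
\]
Hence $\mu_+\le\max(0,\mu_-/2-\pi)$.

Now let $\mu'>\mu_+$, and repeat the construction from $-1/2$ to $-1/N$ with $\eta=1$. This gives $D^2H\ge-\pi-\max(\e,\mu'/2)$. Hence $\mu_-\le\pi+\mu_+/2$.

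Together these give $\mu_+\le\max(0,\mu_+/4-\pi/2)$. So $\mu_+=0$ and $\mu_-\le\pi$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

\subsection{Dimension four}

Let $(I_1,\theta_1)$ and $(I_2,\theta_2)$ be the polar coordinates of $z$ and $w$ on $\C^2$. Fix $\mu$ slightly greater than $\pi$, and let $N$ be large. Proposition \ref{prop:P} gives disk blocks $H^\pm$ with $D^2H^\pm\ge-\mu$, of types
\[
\Big(\frac1N,\,0\Big)\quad\text{and}\quad\Big(-\frac1{N+1},\,\nu\Big),\qquad \nu=-\frac1{N(N+1)}.
\]
Surround $H^+$ with many pairs of annuli from Lemma \ref{lem:farey}, going from $1/N$ to $1/(N+1)$ and back. Treat $H^-$ in the same way, using $-1/(N+2)$. Keep the outer types. Rescale both disks to area $1$, and normalize the constants $c$ and $\varphi$ on their boundaries to zero. With enough annuli, the original blocks occupy disks of arbitrarily small radius $a$.

Define
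\begin{align*}
F^+&=I_1+I_2+H^+(\theta_1,e^{-2\pi i\theta_1}w),&\Sigma^+&=\{F^+=2,\ I_2\le1\},\\
F^-&=I_1+I_2+H^-(\theta_2,e^{-2\pi i\theta_2}z),&\Sigma^-&=\{F^-=2,\ I_1\le1\}.
\end{align*}
Both pieces are bounded by the torus $I_1=I_2=1$. Put $x=N\theta_2-(N+1)\theta_1$. Near this torus their equations are $I_1-1=-v(I_2-1)$ and $I_2-1=-v'(I_1-1)$, where
\[
v=\frac{N+1}N+\frac{\beta(x)}{N^2},\qquad v'=\frac N{N+1}+\frac{\beta_\nu(-x)}{(N+1)^2}.
\]
By the choice of $\nu$ we have $vv'=1$. So $\Sigma=\Sigma^+\cup\Sigma^-$ is smooth.

Outside the disks of radius $a$, all first and second derivatives of $H^\pm$ in $(t,w)$ are $O(1/N)$. Inside them $D^2H^\pm\ge-\mu$ and $|D^2H^\pm|\le C_N$, and the remaining first and second derivatives are at most $C_Na$. Choose $N$ large and then $a$ small. Near $\Sigma^\pm$, the function $F^\pm$ is then $C^1$-close to $I_1+I_2$, and its Hessian on $\R^4$ is at least $2\pi-\mu-o(1)$.

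Thus $\Sigma$ is $C^1$-close to a round sphere, and radial projection identifies it with that sphere. After scaling the radius to $1$, its principal curvatures are at least $1-\mu/2\pi-o(1)$. This is as close to $1/2$ as we like.

On $\Sigma^+$, use $t=\theta_1$ as time and $e^{-2\pi it}w$ as the space variable. Then $I_1d\theta_1+I_2d\theta_2=I\,d\theta-H^+dt+2\,dt$. So the characteristics are the trajectories of $H^+$, and similarly on $\Sigma^-$. All closed characteristics of $\Sigma$ are therefore hyperbolic.

\subsection{Higher dimensions}

Let $j$ be the gauge function of the scaled hypersurface just constructed. On the shell $1/(4\sqrt n)\le|z|\le2$ in $\R^4$, the function $j^2$ is $C^1$-close to $|z|^2$. Its Hessian $2\,dj\otimes dj+2jD^2j$ is at least $1-o(1)$. Let $\chi$ be a fixed cutoff that vanishes for $|z|\le1/(4\sqrt n)$ and equals $1$ for $|z|\ge1/(2\sqrt n)$. Then
\[
W=\chi j^2+(1-\chi)|z|^2
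\]
is smooth and $C^1$-close to $|z|^2$ on $|z|\le2$, and its Hessian is at least $1-o(1)$.

On $(\R^4)^{n/2}$ consider the hypersurface $\{\sum_iW(z_i)=1\}$. It is $C^1$-close to the unit sphere, with principal curvatures at least $1/2-o(1)$. The flow of $\sum W(z_i)$ is a product flow, and each $W(z_i)$ is conserved. Along a closed orbit some $W(z_i)$ is at least $2/n$. That component moves in the region $\chi=1$, so it covers a closed characteristic of a dilate of $\Sigma$. The monodromy is block diagonal, and the corresponding block has an eigenvalue off the unit circle. Hence the orbit is not elliptic. \qed

\section{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

We use two known results.
\begin{itemize}
\item Katok \cite{K2} constructs an area-preserving $C^\infty$ Bernoulli diffeomorphism $\Phi$ of $S^2$ with four distinguished fixed points. Near each of them, $\Phi$ is the time-one map of an autonomous Hamiltonian that vanishes to infinite order at the point.
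\item An ergodic contact flow whose Lyapunov exponents transverse to the flow are non-zero is Bernoulli \cite[Theorem 3.6]{KB}.
\end{itemize}

Remove two of the distinguished points, and regard $\Phi$ as a map of $\T\times[0,1]$ whose germs $U_0,U_1$ are flat along the boundary. By cutting them off close to the boundary, we obtain $U$ with
\begin{equation}\label{eq:flat}
|U_{yy}|\le\e\min(J,1-J).
\end{equation}
Write $\Phi=\phi_\gamma\phi_Ug_0$ as in (S3). Let $K'$ generate $g_0$ during $\sigma\in(0,\sigma_0)$ and $\phi_U$ during $\sigma\in(\frac13,\frac23)$, by reparametrizing time, and let it vanish otherwise. Then
\[
K(\sigma,y,J)=\gamma(J)+K'(\sigma,y-\sigma\gamma'(J),J),\qquad0\le\sigma\le1,
\]
extends $1$-periodically in $\sigma$ and generates $\Phi$.

Let $(\sigma,h)$ be the pullback of $(\theta,I)$ by an area-preserving diffeomorphism compactly supported in the sector $\{|\theta|<\frac14,\ 0<I<1\}$. Take a box $[0,\sigma_0]\times[a,1-a]$, where $(a,1-a)$ contains the $J$-support of the Hamiltonian of $g_0$. As in Step 4 of Lemma \ref{lem:cross}, choose the diffeomorphism so that this box is a thin rectangle of fixed length $\ell$ inside $\{I<\frac12\}$.

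Put $t=\theta_1$ and $y=t-N\sigma$, and evaluate $\sigma$ and $h$ at $e^{-2\pi it}w$. Define $\tilde h\in[0,1]$ by \eqref{eq:implicit} with $q=1$. Let $\Sigma_N$ be the closure of
\[
\{I_1+I_2+\tilde h/N=C_N,\ 0<\tilde h<1\},\qquad C_N=1+(\gamma(1)+1)/N.
\]
The constant is chosen so that $I_1=0$ when $\tilde h=1$.

Near $w=0$ we have $\tilde h/N=I_2/N+N^{-2}\hat K$. Near $z=0$, solving for $\tilde h$ in terms of $I_1$ gives $\tilde h/N=(1-a_NI_1)/N+N^{-2}\hat K$, with $a_N\to1$. In each case $\hat K$ is a function of $\sigma$, $y$ and the small action variable. It is flat where that variable vanishes, and its derivatives are bounded uniformly in $N$. So $\Sigma_N$ is a smooth closed hypersurface.

In each of these descriptions the correction to $I_1+I_2$ tends to zero in $C^1$ as $N\to\infty$. Its Hessian on $\R^4$ is bounded by $|K_{yy}||d\sigma|^2+o(1)$. Where $U$ acts, $\sigma=\theta_2-\theta_1$ and $|d\sigma|^2\le C/\min(I_1,I_2)$, so this bound is at most $C\e+o(1)$ by \eqref{eq:flat}. On the box it is $O(\sigma_0)+o(1)$. Elsewhere $K_{yy}=0$. Choosing $\e$, then $\sigma_0$, then $N$, we make $\Sigma_N$ as $C^2$-close to a round sphere as we like. In particular it is strictly convex.

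By \eqref{eq:forms}, off the two coordinate circles the Reeb flow of $\Sigma_N$ has the section $\sigma=0$, with return map $\Phi$ and bounded return time. So the flow is ergodic and has positive entropy for the Liouville measure. Ruelle's inequality and preservation of volume show that both transverse Lyapunov exponents are non-zero. By \cite{KB} the flow is Bernoulli. Rescaling to radius one completes the proof. \qed

\end{document}
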